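\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\EE}{\mathbf E}
\newcommand{\cE}{\mathcal E}

\title[Curves and surfaces in variable curvature]{Homology of curves and surfaces in negatively curved manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed $n$-manifold with sectional curvature in $[-b^2,-1]$, where $b$ is arbitrary and $n\ge Cb^2$ for an absolute constant $C$. We prove that every integral second homology class of $M$ is represented by a connected closed $\pi_1$-injective quasiconvex surface, and that every rationally null-homologous multicurve in $M$ virtually bounds a connected quasiconvex surface. Both statements hold for any torsion-free hyperbolic group with a reversible random walk whose endpoints almost forget its middle steps. Brownian motion supplies such a walk whenever the bottom of the spectrum is large compared with the lower Ricci bound.
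\end{abstract}

\maketitle

\section{Introduction}

Liu and Markovic \cite{LM} constructed $\pi_1$-injective surfaces with prescribed boundary and prescribed rational homology class in closed hyperbolic $3$-manifolds. We solve the same problem in variable curvature, for manifolds whose dimension is large compared with their pinching, and more generally for a class of hyperbolic groups defined by one inequality (Theorem \ref{main}).

We begin with two special cases. A map of a compact connected surface to a space with hyperbolic fundamental group is called \emph{quasiconvex} if it is injective on $\pi_1$ with quasiconvex image. In both statements $C$ is an absolute constant, and $M$ is a closed Riemannian $n$-manifold with sectional curvature in $[-b^2,-1]$, where $n\ge Cb^2$.

\begin{corollary}\label{closed}
Every class in $H_2(M;\ZZ)$ is represented by a closed connected oriented quasiconvex surface.
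\end{corollary}

\begin{corollary}\label{bounding}
Every rationally null-homologous finite union of homotopically nontrivial oriented loops in $M$ has a finite cover, of the same degree over each loop, which bounds a compact connected oriented quasiconvex surface.
\end{corollary}

For hyperbolic $3$-manifolds, the rational form of the first statement answers a question of Thurston, and the second answers a question of Calegari \cite{LM}. Calegari's question concerns all hyperbolic groups. He settled it for free groups and surface groups \cite{Ca-free,Ca-faces}, and he represented second homology by surface subgroups in graphs of free groups with cyclic edge groups \cite{Ca-homology}. Related results for random groups are in \cite{CW}.

The surface subgroup theorem of Kahn and Markovic \cite{KM1}, on which \cite{LM} is built, has been extended to many other lattices \cite{Ham,KW,KLM,KR}. These extensions rely on homogeneous geometry, and Hamenst\"adt \cite{Ham} raises the case of variable curvature. In the corollaries above the metric need not be close to a locally symmetric one, and in Corollary \ref{closed} there is no passage to a multiple. In large dimension they apply to the manifolds of Gromov and Thurston \cite{GT} with pinching close to $1$. They also apply to quaternionic hyperbolic manifolds, whose fundamental groups have property (T).

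Our main result is stated in terms of a random walk. A \emph{network} for a group is a suitable weighted graph on which it acts freely and cocompactly. The network is \emph{$\epsilon$-forgetful} if a function of the three middle points of a four-step walk loses all but a fraction $\epsilon$ of its $L^2$ norm on conditioning on the two endpoints (Definition \ref{forgetful}).

\begin{theorem}\label{main}
Let $G$ be a torsion-free hyperbolic group with a $10^{-54}$-forgetful network, and let $Z$ be a $K(G,1)$.
\begin{enumerate}
\item Every class in $H_2(Z;\ZZ)$ is represented by a closed connected oriented quasiconvex surface.
\item Let $\Gamma\to Z$ be a finite disjoint union of homotopically nontrivial loops. Every class in $H_2(Z,\Gamma;\QQ)$ has a positive multiple represented by a compact connected oriented quasiconvex surface, each of whose boundary components covers a loop of $\Gamma$.
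\end{enumerate}
\end{theorem}

Here relative homology is that of the mapping cylinder. The surface in (2) will be an essential subsurface of a closed quasiconvex surface. The next theorem supplies networks, and involves neither sectional curvature nor dimension.

\begin{theorem}\label{ricci}
There is an absolute constant $C_0$ with the following property. Let $M$ be a closed Riemannian manifold with torsion-free hyperbolic fundamental group and $\mathrm{Ric}\ge-\kappa$, where $\kappa>0$. If the bottom of the spectrum of the universal cover satisfies $\lambda_0\ge C_0\kappa$, then $\pi_1(M)$ has a $10^{-54}$-forgetful network.
\end{theorem}

In variable curvature there need not be any nearly geodesic planes to approximate. We replace geodesics by random walk paths, and control of shapes by an estimate of probabilities. Our model surface is made of trivalent trees, each carrying a random walk. Neighboring trees are conditionally independent given every fourth point of their common boundary. Forgetfulness makes a path of length $n$ in the model end at a given point with probability $O(100^{-n})$, while only $6^n$ such paths leave each point (Section \ref{Sec-routes}).

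To close the model up, we cut it into pieces with long closed cuffs, discard the atypical pieces (Section \ref{Sec-good}), and glue the rest with a small twist (Section \ref{Sec-gluing}). The twist, and the use of each piece with both orientations, come from \cite{KM1}. The passage from an invariant random gluing along a tree to a finite gluing is in the spirit of Bowen \cite{Bow}. The local lemma for random bijections \cite{LS} takes the place of Hall's marriage theorem, and it also yields connectedness.

Homology is controlled by a cobordism group of cuffs (Section \ref{Sec-cobordism}). This is modeled on the good pants homology of \cite{KM2} and the panted cobordism group of \cite{LM}; a version for words in a free group appears in \cite{CW}. The theorems are proved in Section \ref{Sec-proofs}. They do not settle Calegari's question for all hyperbolic groups, and they do not recover the theorem of \cite{LM} in dimension three; see Section \ref{Sec-conclusions}.

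\section{Methodology}

We first choose a finite collection of pieces that carries the homology class and has no boundary, in an algebraic sense. We then add a large null-homologous collection and glue. This section sets up the objects and states one theorem for each step.

\subsection{Networks}
Let $G$ be a torsion-free hyperbolic group. A \emph{network} for $G$ is a free $G$-set $V$ with finitely many orbits, together with a symmetric $G$-invariant function $\omega\colon V\times V\to\QQ_{\ge0}$ with $\omega(x,x)>0$. Let $\hat X$ be the graph joining distinct $x,y$ when $\omega(x,y)>0$. We require $\hat X$ to be connected and locally finite, and to become simply connected when its triangles are filled. Its metric is denoted by $d$.

Put $\pi(x)=\sum_y\omega(x,y)$, scaled to have total mass $1$ on $V/G$, and $p(x,y)=\omega(x,y)/\pi(x)$. Paths carry the infinite \emph{stationary measure} $\pi(x_0)\prod p(x_i,x_{i+1})$. A step from $x$ to $x$ is a \emph{pause}.

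\begin{definition}\label{forgetful}
The network is \emph{$\epsilon$-forgetful} if, for the stationary measure on $V^5$ and every square-integrable $F$,
$$\big\|\EE[F(x_1,x_2,x_3)\mid x_0,x_4]\big\|_2\le\epsilon\|F\|_2 .$$
\end{definition}

Taking $F=F(x_1)$ shows that the Markov operator then has norm at most $\epsilon$ on $L^2(V,\pi)$. Until Section \ref{Sec-proofs} we fix such a network, with $\epsilon=100^{-27}$. Let $X=\hat X/G$, and build $Z$ by attaching cells to $X$. Fix a vertex $v_0$ of $X$, and $B\ge2$ such that all positive transition probabilities are at least $1/B$. The walk on the finite graph $X$ is irreducible and aperiodic. Hence its $t$-step transition probability from $v$ to $v'$ is
\begin{equation}\label{mixing}
\pi(v')\big(1+O(e^{-ct})\big).
\end{equation}

A \emph{labeling} of a graph sends vertices to vertices of $X$ and edges to steps. On a simply connected complex we lift the labels to $V$, and write $d(a,b)$ for the distance between the labels of $a$ and $b$. A \emph{walk on a tree} is the random labeling obtained by labeling a root according to $\pi$ and each further edge according to $p$. By reversibility the root does not matter. A \emph{bridge} is a walk conditioned on its endpoints.

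\subsection{Constants}\label{constants}
Fix loops $\gamma_1,\dots,\gamma_r$ in $X$ at $v_0$, where $r\ge0$, each nontrivial in $G$. By inserting pauses, assume that they have the same even length $k$ and that each begins with two pauses. We make the following choices in order.

Choose $\sigma_0\in(0,1)$ so that every sufficiently long subpath of a lift of $\gamma_i^\infty$, of length $t$, has its endpoints at distance at least $\sigma_0t$. Choose $0<\sigma\le\sigma_0/2$ so that balls of radius $\sigma n$ in $\hat X$ have $O(1.1^{\sigma_0n/14})$ vertices.

Choose an integer $\Lambda$ with the following property, for every $n_0\ge1$. If a sequence $(x_i)$ has $d(x_i,x_{i+1})\le6$, and $d(x_i,x_j)\ge\sigma|i-j|$ whenever $n_0\le|i-j|\le\Lambda n_0$, then it is a quasigeodesic with constants independent of the sequence. This is the local-to-global principle \cite[Chapter 3]{CDP}, applied after dividing the metric and the parameter by $n_0$.

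Choose an integer $A$ with
\begin{equation}\label{A}
B^{100}(2/3)^{\sigma_0A/14}\le 1/2,
\end{equation}
and an even integer $q\ge20(\Lambda A+10)$.

The tiling of the hyperbolic plane by regular $q$-gons, three at each vertex, has a bipartite $1$-skeleton. By residual finiteness, some finite-index torsion-free group of symmetries, preserving colors and orientation, moves every vertex more than $10q$ in that graph. Let $Y$ be the quotient ribbon graph, and $f$ its number of faces. Then $Y$ has girth $q$, two faces share at most one edge, and a path that leaves a face and returns to it has length at least $q/2$.

Finally let $R$ be a large multiple of $8k$ (of $8$ if $r=0$), and put
$$n_0=AR,\qquad n_1=\Lambda n_0,\qquad L=qR .$$
The letters $C,c$ denote positive constants independent of $R$.

\subsection{Pieces and the boundary operator}
Replace each edge of $Y$ by a path of length $R$, called a \emph{leg}. The vertices of $Y$ are called \emph{tripods}, and are black or white. The vertices of a leg whose distance from its black end is $1$ modulo $4$ are its \emph{anchors}. On each leg, replace the segment between the anchors at distances $R/2+1$ and $R/2+5$ by a bigon, that is, by two paths of length $4$ bounding a disc. The result thickens to a compact surface with $f$ boundary circles of length $L$, which we call \emph{faces}.

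A \emph{piece} $P$ consists of a labeling of this complex in which each bigon is null-homotopic in $Z$, an orientation, and an identification of each face with $\ZZ/L$ that puts the tripods at even positions. Each face then has:
\begin{itemize}
\item a \emph{cuff}, the parametrized closed path $w\colon\ZZ/L\to X$ that labels it;
\item a \emph{sign}, which compares the parametrization with the boundary orientation;
\item a \emph{foot} $j\in2\ZZ/2R\ZZ$, the position of its black tripods.
\end{itemize}
Let $\partial P$ be the signed formal sum of the cuffs, and let $[P]\in H_2(Z,X)$ be the class of $P$. Reversing the orientation gives the \emph{mirror} $\bar P$, and negates both. A piece is \emph{flat} if the two sides of every bigon have the same labels; then $[P]=0$.

The law $Q$ on pieces is defined as follows. Label the tripods independently according to $\pi$, and the legs by bridges in $X$. Label the second side of each bigon by an independent four-step bridge in $\hat X$. Choose the orientation and the parametrizations uniformly. Let $m(w)$ be the product of the transition probabilities along $w$. By \eqref{mixing}, the cuff of a face with given sign and foot has law $(1+O(e^{-cR}))m$.

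Two faces with the same cuff and opposite signs may be glued if their feet satisfy $j_-=j_++R+2$ or $j_-=j_+$. We call the gluing \emph{twisted} in the first case and \emph{straight} in the second. In a twisted gluing, each tripod of either piece has a tripod of the other color two steps ahead of it, in its own boundary orientation. Straight gluings will be rare, and serve only to balance numbers.

A \emph{hinge} for $\gamma_i$ is a pair of flat pieces $(H^+,H^-)$ with all tripods labeled $v_0$, joined by one twisted gluing. The glued faces have cuff $\gamma_i^D$, where $D=L/k$, and the face of $H^+$ has sign $+$ and foot $0$. Let $\partial'H^\pm$ be the signed sum of the other cuffs of $H^\pm$. A random hinge consists of two independent pieces of law $Q$, conditioned on these requirements.

\subsection{From pieces to surfaces and homology}
In Section \ref{Sec-good} we single out \emph{good} pieces and hinges.

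\begin{theorem}\label{gluing}
For large $R$ the following holds. Let $(H_i^+,H_i^-)$ be finitely many good hinges, possibly none, and let $\cE^\pm$ be finite collections of good pieces with
$$\partial\cE^\pm+\textstyle\sum_i\partial'H_i^\pm=0 .$$
Then there is a closed connected oriented quasiconvex surface $S\to Z$, with a connected subsurface $S^+$ of class $[\cE^+]\in H_2(Z,X)$, whose boundary consists of the glued faces of the $H_i^+$. If there are no hinges, $S^+=S$.
\end{theorem}

\begin{theorem}\label{homology}
Let $\alpha\in H_2(Z,X)$ be the image of an integral class in $H_2(Z,\bigsqcup\gamma_i)$ whose boundary is the fundamental class. For large $R$ the following holds.
\begin{enumerate}
\item If $r=0$, there is a finite collection $\cE$ of good pieces with $\partial\cE=0$ and $[\cE]=\alpha$.
\item If $r>0$, there are good hinges $(H_i^+,H_i^-)$ for the $\gamma_i$, and finite collections $\cE^\pm$ of good pieces, with $\partial\cE^\pm+2\sum_i\partial'H_i^\pm=0$ and $[\cE^\pm]=\pm2D\alpha$.
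\end{enumerate}
\end{theorem}

\section{Geometry of routes}\label{Sec-routes}

Glue oriented copies of the unlabeled piece along all their faces, each gluing being twisted or straight. Let $\tilde S$ be the universal cover of the resulting surface. Its pieces are infinite trees with bigons, and its cuffs are bi-infinite paths. In this section we describe a second decomposition of $\tilde S$, which is independent of $R$ in all respects that matter, and use it to estimate displacements.

\subsection{Lines and webs}
Across a cuff, each tripod has a \emph{partner}, two steps ahead or at the same place. So each leg has a partner too. A leg lies on two cuffs, which traverse it in opposite directions, and its two partners are therefore shifted in opposite directions. Thus the legs fall into bi-infinite sequences $(e_i)$, called \emph{lines}. In a coordinate along the line, $e_i$ runs from a tripod $u_i$ at position $s_i$ to a tripod $u_i'$ at position $s_i+R$, and $s_{i+1}-s_i$ is $2$ or $0$.

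The gluing is \emph{sparse} if any $R$ consecutive gluings along a line include at most one straight gluing. We assume this throughout the section.

Join partner tripods by the segment of cuff between them. This produces trivalent trees, called \emph{webs}, whose edges have length $2$ or $0$. The paths $(u_i)$ and $(u_i')$ are the two \emph{shores} of the line. Each web edge lies on two shores, and two shores in one web are disjoint or share a single edge. Arcs crossing the legs at their midpoints fit together into disjoint properly embedded curves, one for each line, and each complementary region contains one web. Hence the webs and lines are the vertices and edges of a tree.

A twist moves a tripod two steps and changes its color. So the anchors of all the legs of a line occupy one residue class of positions modulo $4$. They cut the line into \emph{blocks}. As $i$ increases, the bigon of $e_i$ passes over every block. Each block therefore has at least two \emph{versions}, which are paths of length $4$ between its anchors. Consecutive versions bound a bigon, and the two extreme versions lie on the two shores.

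No tripod is an anchor. A web edge of length $2$ begins one leg from its black end, and another leg from its white end. Consequently:
\begin{equation}\label{anchor}
\text{a web edge contains no anchor of at least one of its two lines.}
\end{equation}

\subsection{The free model}
The \emph{free model} is the following random labeling of $\tilde S$. Label one piece by a walk on its tree, with an independent bridge on the second side of each bigon. Label each further piece by the same law, conditioned on the cuff that is already labeled.

\begin{lemma}\label{web}
In the free model every web carries a walk, and the two sides of each line are conditionally independent given the labels in $V$ of its anchors.
\end{lemma}

\begin{proof}
Define a second law. Label one web by a walk. Label all other versions of the blocks on its shores by independent bridges. Extend the labels from each new shore to a walk on the next web, and continue. This law has both stated properties. The versions of a block are exchangeable, so we may equally begin with any one version of each block and obtain the others as bridges. In particular the initial web does not matter. We show that this is the free law.

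Fix a piece $P$. For each leg $e$ of $P$, follow one side of $e$, and continue beyond each end along the shore through that end. This path uses one version of each block of the line of $e$. The union $U$ of these paths is a tree, since the three paths at a tripod overlap only in the three web edges there. Each path agrees with the shore near the tripod. Exchanging versions one line at a time therefore shows that $U$ carries a walk, and that all other labels are obtained from $U$ by sampling bridges and by growing trees.

Label $P$ first. The rest of $U$ consists of rays, each growing from a cuff of $P$ into the region behind that cuff. Every further version of a block can be sampled from an adjacent version, and every further part of a web grows from a labeled vertex. Apart from the bigons of $P$, each such step takes place in one complementary region of $P$ together with its cuff. Hence $P$ has the free law, and given $P$, these regions are independent and depend only on their cuffs. These properties, for all $P$, characterize the free model.
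\end{proof}

\subsection{Routes}
On each line, join $u_i$ to $u'_{i-R/2}$ by a \emph{rung}. By sparseness, the positions of these two tripods differ by at most $2$. The tripods, web edges and rungs form a connected $6$-regular graph, and adjacent vertices have labels at distance at most $6$.

The \emph{route} from a tripod $a$ to a tripod $b$ is the following path in this graph. While $b$ is in another web, move in the current web to the nearest tripod on the shore of the next line separating us from $b$, and cross by the rung there. In the last web, move to $b$. Subpaths of routes are routes, and at most $6^n$ routes of length $n$ leave each tripod.

\begin{lemma}\label{estimate}
Consider a route of length $n$ in the free model. Given the label in $V$ of either endpoint, the other endpoint has any given label with probability at most $C\,100^{-n}$.
\end{lemma}

\begin{proof}
Let the route cross the lines $\ell_1,\dots,\ell_h$ and visit the webs $W_0,\dots,W_h$. For $0<i<h$, let $J_i\subset W_i$ be the edge common to the shores of $\ell_i$ and $\ell_{i+1}$ if there is one, and the arc joining these shores otherwise. Let $J_0$ and $J_h$ be the arcs joining $a$ and $b$ to the shores of $\ell_1$ and $\ell_h$; if $h=0$, let $J_0$ join $a$ to $b$. Write $J_i^-$ and $J_i^+$ for the intersections of $J_i$ with the shores of $\ell_i$ and $\ell_{i+1}$, with $J_0^-=a$ and $J_h^+=b$.

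By Lemma \ref{web}, the labels of $J_0^-,J_0^+,J_1^-,\dots,J_h^+$ form a Markov chain, and each term carries the stationary measure. Each transition is a contraction of $L^2$ spaces. We bound the norm of their product.

In $W_i$ the route takes $r_i$ steps along the shore of $\ell_i$, with $r_0=0$, and then $t_i$ steps along $J_i$. Here $t_i=0$ if $J_i$ is a common edge. Two adjacent web edges lie on a common line, so they do not both have length $0$. Hence $t$ consecutive web edges have total length at least $t-1$, and the transition from $J_i^-$ to $J_i^+$ has norm at most $\epsilon^{t_i-1}$.

The transition from $J_{i-1}^+$ to $J_i^-$ factors through conditional expectation on the anchors of $\ell_i$. It satisfies two bounds.

First, these two sets are at least $r_i-5$ apart along the line. So at least $r_i-11$ steps of a walk lie between the anchors that separate them, and the norm is at most $\epsilon^{r_i-11}$.

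Second, suppose that one of the two sets contains no anchor of $\ell_i$. It then lies among the three middle vertices of a block, and the norm is at most $\epsilon$ by Definition \ref{forgetful}. By \eqref{anchor}, this happens for at least one of any two consecutive lines. It also happens for the first and the last line, so it happens at least $h/2$ times.

The product thus has norm at most $\epsilon^E$, where
$$E=\max\Big(h/2,\ \sum(r_i-11)_++\sum(t_i-1)_+\Big).$$
Since $n=h+\sum(r_i+t_i)\le 13h+1+E\le27E+1$, the norm is at most $100^{1-n}$. Testing on point masses proves the lemma, because $\pi$ takes only finitely many values.
\end{proof}

\subsection{Comparison with closed pieces}
The \emph{chain} of a route is the sequence of pieces $P_0,\dots,P_h$ on the geodesic from $a$ to $b$ in the tree dual to the cuffs. A web edge crosses one cuff and a rung crosses $R/2$ cuffs, so $h\le Rn$.

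Let $c_i$ be the cuff between $P_{i-1}$ and $P_i$, and put $c_0=a$, $c_{h+1}=b$. Let $U_i\subset P_i$ be the leg common to $c_i$ and $c_{i+1}$ if there is one, and the arc joining them otherwise. Let $I_i$ be the smallest segment of $c_i$ containing $U_{i-1}\cap c_i$ and $U_i\cap c_i$, with $I_0=a$ and $I_{h+1}=b$. The \emph{skeleton} of the route consists of the trees $N_i=I_i\cup U_i\cup I_{i+1}$, with the bigons on them. Its labels determine $d(a,b)$.

In the \emph{closed model}, one piece of the chain carries the lift of a piece of law $Q$. Each further piece carries the lift of a piece of law $Q$, conditioned on the cuff already labeled.

\begin{lemma}\label{comparison}
For large $R$, and a route of length $n$:
\begin{enumerate}
\item The tree $N_i$ uses at most $3n/R+20$ legs of $P_i$. All but at most $12$ of them lie on lines crossed by the route.
\item If $n\le n_1$, consecutive cuffs of the chain cover different faces, and the law of the skeleton in the closed model is at most twice its law in the free model. This remains true conditionally on a cuff of a piece of the chain.
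\end{enumerate}
\end{lemma}

\begin{proof}
Apart from $U_i$, the tree $N_i$ lies in an arc of legs of $P_i$. Let $e$ be a leg of this arc other than the first three and the last three. Its line separates the ends of the arc. That line enters $P_{i-1}$ only if $e$ lies on $c_i$. It then does so along a partner of $e$, which is not in $U_{i-1}$ and so does not lie on $c_{i-1}$. Hence it does not separate $a$ from the beginning of the arc. The same holds for $b$, so the route crosses this line.

Suppose the route crosses the lines of three consecutive legs. It crosses the middle line by a rung within one web edge of one end of the leg. It then follows the opposite shore to within one web edge of the other end, which takes at least $R/2-2$ steps. This proves (1).

If $n\le n_1$, then $N_i$ uses fewer than $q/4$ legs. So it embeds in $Y$, and meets each face in a connected set. In either model, the labels of $N_i$ given $c_i$ depend only on $I_i$. By \eqref{mixing}, the two conditional laws agree up to a factor $1+O(e^{-cR})$. There are $O(R^2)$ pieces in the chain, which gives (2).
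\end{proof}

\section{Good pieces}\label{Sec-good}

Call a route \emph{slow} if its length satisfies $n_0\le n\le n_1$ and $d(a,b)<\sigma n$. We shall discard the pieces that make slow routes too likely.

Fix a piece $P$ and a lift $\tilde P$. Consider the routes with $n_0\le n\le n_1$ whose chain contains $\tilde P$, up to the deck group of $\tilde P$. Some step of such a route passes through $\tilde P$, so at most $CRn6^n$ of them have length $n$.

For each route, consider the ways of declaring the gluings of its chain twisted or straight that are sparse when all other gluings are twisted. Give such a pattern the weight $R^{-3s}$, where $s$ counts its straight gluings not involving $\tilde P$. These weights add up to at most $4(1+R^{-3})^{Rn_1}\le5$. Let $\Phi(P)$ be the weighted sum, over routes and patterns, of the probability that the route is slow in the closed model started from $P$. Define $\Phi$ for a hinge in the same way, with both of its pieces given.

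A ball of radius $\sigma n$ has $O(2^n)$ vertices. So Lemmas \ref{estimate} and \ref{comparison} give, for large $R$,
\begin{equation}\label{mean}
\EE_Q\big[\Phi(P)+\Phi(\bar P)\big]\le CR\sum_{n\ge n_0}n\,6^n50^{-n}\le8^{-n_0}.
\end{equation}

\begin{definition}
A cuff $w$ is \emph{good} if the expectation of $\Phi(P)+\Phi(\bar P)$ is at most $4^{-n_0}$ conditionally on any given face having cuff $w$, with any sign and foot. A piece is \emph{good} if its cuffs are good and $\Phi(P)+\Phi(\bar P)\le2^{-n_0}$. A hinge is \emph{good} if its unglued cuffs are good and $\Phi\le R^{-4}$.
\end{definition}

Goodness of a piece is preserved by taking the mirror and by reparametrizing faces.

\begin{lemma}\label{good}
For large $R$:
\begin{enumerate}
\item A piece of law $Q$ fails to be good with probability at most $CR\,2^{-n_0}$.
\item Given that one face has a specified good cuff, sign and foot, the piece fails to be good with probability at most $2^{-R}$.
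\item A random hinge is good with probability tending to $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{mean} and Markov's inequality, the cuffs that are not good have $m$-measure at most $CR\,2^{-n_0}$. This gives (1).

In (2), the inequality $\Phi(P)+\Phi(\bar P)\le2^{-n_0}$ fails with probability at most $2^{-n_0}$. Any other face shares at most one leg with the given face, so the conditional law of its cuff is at most $CB^Rm$. Now apply \eqref{A}.

The same bound shows that the unglued cuffs of a random hinge are good with probability tending to $1$. For (3), it remains to show that the expectation of $\Phi$ is exponentially small. Conditioning on flatness and on the labels of tripods costs a bounded factor. By Lemma \ref{comparison} we may work in the free model. The skeleton of a route meets at most one lift of the glued cuff in the given pieces. Call this lift $\beta$.

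Suppose the route crosses at most $40$ of the lines through the legs of $\beta$. Its skeleton then meets $\beta$ in at most $60R$ edges. Prescribing $\beta$ multiplies probabilities by at most $CB^{60R}$, so these routes contribute at most $CB^{60R}8^{-n_0}$.

Suppose it crosses more than $40$ of them. These lines are consecutive along $\beta$. Let $a'$ be the tripod from which the route crosses the second of them, and $b'$ the tripod from which it crosses the last. Both lie on $\beta$. Let $n'$ be the length of the route between them, and $n''=n-n'$. The distance from $a'$ to $b'$ along $\beta$ is at least $n'$, so $d(a',b')\ge\sigma_0n'$. If the route is slow, then $\sigma_0n'-6n''<\sigma_0n/2$. Hence $n''>\sigma_0n/14$.

The skeletons of the two outer parts meet $\beta$ within $15$ legs of $a'$ and of $b'$. These segments are disjoint, so the two parts are independent given $\beta$. Apply Lemma \ref{estimate} to the longer part, whose length is at least $n''/2$. The route is slow with probability at most
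$$CB^{30R}\,1.1^{n''}\,100^{-n''/2}.$$
For given $n$ and $n''$ there are at most $Cn^26^{n''}$ such routes. Their total contribution is at most $CR^CB^{30R}(2/3)^{\sigma_0n_0/14}$. Both contributions are exponentially small by \eqref{A}.
\end{proof}

\section{Quasiconvex connected gluing}\label{Sec-gluing}

In this section we prove Theorem \ref{gluing}. Suppose that finitely many pairs of finite sets are matched by independent uniform bijections. An \emph{elementary event} prescribes some of the matched pairs. Lu and Sz\'ekely \cite{LS} show that joining elementary events that involve a common element gives a negative dependency graph. The lopsided local lemma, with each event weighted by twice its probability, then gives the following.

\begin{lemma}\label{LLL}
Suppose that each event in a family of elementary events involves at most $s$ elements. Suppose that, for each element, the probabilities of the events involving it sum to at most $\tau$, where $s\tau\le1/4$. Then with positive probability none of them occurs. Conditioning on this multiplies the probability of any elementary event involving $t$ elements by at most $e^{4\tau t}$.
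\end{lemma}

\subsection{Balancing the faces}
For a good cuff $w$, let $\mu(w,j)$ be the $Q$-expectation of the number of faces of good pieces with cuff $w$, sign $+$ and foot $j$. Taking mirrors shows that sign $-$ gives the same number. By Lemma \ref{good}(2),
$$\mu(w,j)=\big(1+O(e^{-cR})\big)\frac{f}{2R}\,m(w).$$
Choose a rational number $a(w)<\min_j\mu(w,j)$ with $a(w)\ge(1-e^{-cR})\max_j\mu(w,j)$, decreasing $c$ if necessary.

Mark at most one face of each good piece as straight, choosing a given face with probability $1-a(w)/\mu(w,j)$. Mark the other faces as twisted. This gives a rational measure on marked pieces. For a large and sufficiently divisible integer $N$, take $N$ times this measure as a collection of marked pieces. It has relative class zero, since each piece occurs as often as its mirror.

The \emph{class} of a face consists of its cuff, sign, foot and mark. Each class is to be matched with the class that has the same cuff and mark, the opposite sign, and the foot required by the mark. These two classes have equal size: it is $Na(w)$ if they are twisted, and $N(\mu(w,j)-a(w))$ if they are straight.

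Take two copies of this collection. Add $\cE^+$ and the $H_i^+$ to the first, and $\cE^-$ and the $H_i^-$ to the second, with all new faces marked twisted. We shall match the unglued faces within each copy.

To restore the balance in one copy, fix $w$, and let $E_\pm(j)$ count its new faces by sign and foot. The hypothesis of Theorem \ref{gluing} gives $\sum_jE_+(j)=\sum_jE_-(j)$. The map $j\mapsto j'=j+R+2$ is a single cycle on $2\ZZ/2R\ZZ$. So there are integers $y_j$ with
$$E_+(j)-y_j=E_-(j')-y_{j'} .$$
Increase the number of straight faces with cuff $w$ and foot $j$ by $y_j$, for each sign, by changing marks on the original pieces. For large $N$ this can be done with at most one straight face on each piece. It changes a number of marks that is bounded independently of $N$.

Now match the classes by independent uniform bijections. From here on $R$ is fixed and large, and $N\to\infty$.

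\subsection{Excluding slow routes}
Consider three kinds of elementary events:
\begin{enumerate}
\item[(i)] a sequence of distinct pieces is glued sparsely into the chain of a slow route;
\item[(ii)] a sequence of at most $R$ gluings along a line, between distinct pieces, includes two straight gluings;
\item[(iii)] the gluings form a cycle of length at most $Rn_1$.
\end{enumerate}
Each involves $O(R^2)$ faces. We claim that, for each piece, the probabilities of the events involving it sum to at most $R^{-3}$.

Every class has size at least a positive multiple of $N$. So the events (iii) contribute $O(1/N)$. So do the events that use an added piece or a changed mark away from the given piece or hinge.

In the limit, the remaining events are counted by a Markov chain. Across each face it chooses a piece of law $Q$, conditioned on that cuff, sign and foot and on being good. By Lemma \ref{good}(2), each step is dominated by $(1-2^{-R})^{-1}$ times a step of the closed model. Each further face is straight with probability at most $e^{-cR}\le R^{-3}$. Hence the events (i) contribute at most $2\Phi+o(1)$, where $\Phi\le R^{-4}$ for good pieces and hinges. In particular no slow route lies within one piece or hinge. Since a piece has at most one straight face, the events (ii) contribute at most $CR^2e^{-cR}$. This proves the claim.

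By Lemma \ref{LLL}, with positive probability none of these events occurs. Consider a component $S$ of such a gluing. It is sparse. By (iii) and Lemma \ref{comparison}(2), the chain of any route of length at most $n_1$ projects to distinct pieces, so no route is slow. By the choice of $\Lambda$, all routes map to uniform quasigeodesics in $\hat X$.

The group $\pi_1(S)$ acts freely and cocompactly on the graph of web edges and rungs, and any two of its vertices are joined by a route. Thus $\pi_1(S)\to G$ is a quasi-isometric embedding. Its kernel is finite, hence trivial. So $S$ is quasiconvex.

\subsection{Connectedness}
Let $S^+$ be the surface formed by the first copy of the collection. We show that, conditionally on the absence of (i)--(iii), it is connected with probability tending to $1$.

Let $\mathcal A$ be a set of $s\ge1$ of its pieces, containing at most half of them. Suppose that a class $K$ has $n_K$ faces, of which $k_K$ belong to $\mathcal A$, and put
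$$\Theta=\prod_K\binom{n_K}{k_K}.$$
The unconditional probability that $\mathcal A$ is a union of components is $0$ or $\Theta^{-1/2}$.

The \emph{type} of a piece is the marked piece of which it is a copy. The number $T$ of types is bounded independently of $N$. Consider the sets with the same number of pieces of each type as $\mathcal A$. Each type has at least $f-1\ge4$ faces to be matched. So Vandermonde's identity shows that there are at most $\Theta^{1/4}$ such sets.

Call $K$ \emph{full} if $k_K>0.9\,n_K$, and let $t$ be the number of faces in full classes. These make up at most a fraction $0.56$ of all faces. For each face of $Y$ choose an \emph{opposite} face disjoint from it. Under $Q$, the data of a face and of its opposite are independent. So by Lemma \ref{good}(2), in each class at least a fraction $0.4$ of the faces have their opposite in a class that is not full. In a full class, at least a fraction $0.3$ have this property and belong to $\mathcal A$. Hence the number of faces of $\mathcal A$ in classes that are not full is at least
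$$\max\big(0.3\,t/f,\ (f-1)s-t\big)\ge s/5 .$$

Since $\binom nk\ge(n/k)^k$, we get $\Theta\ge(10/9)^{s/5}$. In particular some binomial coefficient exceeds $1$, so also $\Theta\ge c_RN$ for some $c_R>0$. By the last assertion of Lemma \ref{LLL}, the conditional probability that $S^+$ is disconnected is at most
$$\sum_{s\ge1}(s+1)^T\,e^{4fs/R^3}\,(10/9)^{-s/40}\,(c_RN)^{-1/8}.$$
For large $R$ the series converges, and it tends to $0$ as $N\to\infty$.

Choose a gluing with $S^+$ connected, and let $S$ be the closed component containing it. The class of $S^+$ is $[\cE^+]$, because hinges are flat. This proves Theorem \ref{gluing}. \qed

\section{The cobordism group of cuffs}\label{Sec-cobordism}

In this section we prove Theorem \ref{homology}. Let $\Omega$ be the quotient of
$$\ZZ[\text{good cuffs}]\oplus H_2(Z,X)$$
by the relations $\partial P=[P]$, for all good pieces $P$. If $y+\xi$ vanishes in $\Omega$, where $y$ is a combination of cuffs and $\xi\in H_2(Z,X)$, then there is a collection $\cE$ of good pieces with $\partial\cE+y=0$ and $[\cE]=\xi$. Indeed, negative coefficients can be removed by taking mirrors. So it suffices to compute in $\Omega$.

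By Lemma \ref{good}(2), every good cuff $w$ occurs in a good piece. Reparametrizing that face shows that its class $[w]\in\Omega$ is invariant under even rotations and changes sign under even reflections. In particular $[w]$ does not remember a foot.

All pieces used below have their tripods labeled $v_0$. Their legs are thus loops of length $R$ at $v_0$, which we read from black to white. We write $1$ for a constant loop of the appropriate length. Apart from at most five prescribed legs, each piece is random, with a law of bounded density with respect to $Q$. There are at most $R^CB^{5R}$ choices of the prescribed data. By Lemma \ref{good}(1) and \eqref{A}, with probability tending to $1$ all these pieces are good, and we assume so.

\subsection{Changing one leg}
A \emph{context} is a concatenation of $q-1$ loops of length $R$ at $v_0$. Fix a random context $x_0$ made of independent bridges. For each loop $e$ of length $R$ put
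$$\psi(e)=[ex_0]-[1x_0].$$

\begin{lemma}\label{context}
Let $x$ be a random context independent of $x_0$. Suppose that, outside at most four prescribed legs, its law has bounded density with respect to independent bridges. Then $[ex]-[1x]=\psi(e)$ for all $e$, with probability tending to $1$.
\end{lemma}

\begin{proof}
Two adjacent faces of $Y$ share exactly one edge. Choose a flat piece in which they read $ex$ and the reverse of $ex_0$, with the remaining legs random and not depending on $e$. Subtract the relation for $e=1$ from the relation for $e$.
\end{proof}

The exceptional probability in this lemma is exponentially small even after a union bound over the prescribed legs. We may therefore apply it to all the contexts below at once.

\begin{lemma}\label{theta}
For a loop $u$ at $v_0$ of even length at most $R$, put $\theta(u)=\psi(u1)$. Then $\theta(uu')=\theta(u)+\theta(u')$ whenever both sides are defined. If a fixed loop $u$ is null-homotopic in $Z$ and $R$ is large, then $\theta(u)$ is the class $\langle u\rangle\in H_2(Z,X)$ of a null-homotopy.
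\end{lemma}

\begin{proof}
Let $aub$ and $au'b$ be loops of length $R$, where all factors are loops at $v_0$ of even length. We claim that $\psi(aub)-\psi(au'b)$ depends only on $u$ and $u'$.

Place either loop between two constant legs, and complete it to a cuff by a random path. Condition this path to be at $v_0$ at the original tripods, and also at the tripods shifted by the length of $a$. This costs a bounded factor. Applying Lemma \ref{context} with both sets of tripods gives
$$\psi(aub)-\psi(au'b)=\psi(ub1)-\psi(u'b1).$$
Shifting the other way shows that this also equals $\psi(1au)-\psi(1au')$. The two identities together prove the claim, and additivity follows.

Next suppose that $u$ and $u'$ have bounded length, and that their lifts to $\hat X$ differ in one interior vertex. Put an even number of pauses in front of them, so that this vertex falls inside the bigon of a leg. Compare a piece having this bigon with a flat piece, as in Lemma \ref{context}. The result is $\theta(u)-\theta(u')=\langle u\bar u'\rangle$.

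Since $\hat X$ with its triangles filled is simply connected, any null-homotopic loop, once padded with enough pauses, can be contracted by such changes. The classes $\langle\cdot\rangle$ are well defined and add up, because $\pi_2(Z)=0$.
\end{proof}

In particular $\theta(\bar u)=-\theta(u)$ for fixed $u$. Represent the given relative class by a connected oriented surface bounded by the $\gamma_i$, and cut it open to a disc. We obtain loops $t_i,a_j,b_j$ of even length such that
$$u=\prod_it_i\gamma_i\bar t_i\prod_j[a_j,b_j]$$
is null-homotopic and $\langle u\rangle=\alpha$. For large $R$, Lemma \ref{theta} gives
\begin{equation}\label{alpha}
\sum_i\theta(\gamma_i)=\alpha\quad\text{in }\Omega .
\end{equation}
When $r=0$ this says that $\alpha$ vanishes in $\Omega$, which is Theorem \ref{homology}(1).

\subsection{The boundary of a hinge}
Consider a random cuff $w=e_1\bar e_2e_3\cdots\bar e_q$ with at most one prescribed leg. Replace its legs, one at a time, by those of an independent reference cuff. Apply Lemma \ref{context} to the cuff or to its reverse at each step. We obtain
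\begin{equation}\label{formula}
[w]=z+\sum_i(-1)^{i+1}\psi(e_i),
\end{equation}
where $z\in\Omega$ depends only on $x_0$ and the reference cuff. Applying this to an independent random cuff and to its reverse shows that $2z=0$.

Choose independent random hinges for the $\gamma_i$. They are good by Lemma \ref{good}(3), and \eqref{formula} applies to all their unglued faces. Each leg occurs on two faces, in opposite directions. So in the sum over the unglued faces, all legs cancel except those of the glued face. The latter are powers of $\gamma_i^{\pm1}$, up to the position of two pauses. By Lemma \ref{theta},
$$\partial'H_i^\pm=(f-1)z\mp D\,\theta(\gamma_i).$$
Together with \eqref{alpha}, this gives $2\sum_i\partial'H_i^\pm\pm2D\alpha=0$ in $\Omega$. Theorem \ref{homology}(2) follows. \qed

\section{Quasiconvex surfaces in groups and manifolds}\label{Sec-proofs}

\subsection{Proof of Theorem \ref{main}}
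Since $H_2(X)=0$, the map $H_2(Z)\to H_2(Z,X)$ is injective. So (1) follows from Theorem \ref{homology}(1) and Theorem \ref{gluing}, with no hinges and with $\cE^-$ empty.

For (2), pass to a multiple that is integral. Replace each loop by the power given by its coefficient in the boundary of the class, and discard the loops with coefficient zero. If none remain, apply (1). Otherwise we are in the situation of Theorem \ref{homology}(2). Apply Theorem \ref{gluing}, using each hinge twice.

The surface $S^+$ has two boundary components reading $\gamma_i^D$ for each $i$, and its class in $H_2(Z,X)$ is $2D\alpha$. As $H_2(X)=0$, a class in $H_2(Z,\Gamma)$ is determined by its boundary and its image in $H_2(Z,X)$. So $S^+$ represents a positive multiple of the given class. Its boundary curves are essential in the closed quasiconvex surface $S$, so $S^+$ is quasiconvex too. \qed

\subsection{Brownian motion is forgetful}
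We turn to Theorem \ref{ricci}. Let $\mathsf H_t=e^{t\Delta}$ be the heat semigroup on $\tilde M$, with kernel $h_t$. Put $\tau=1/\kappa$. Let $x_0,\dots,x_4$ be the positions of Brownian motion at times $0,\tau,\dots,4\tau$, with $x_0$ distributed by volume.

\begin{lemma}\label{brownian}
There is an absolute constant $c_0>0$ such that
$$\big\|\EE[F(x_1,x_2,x_3)\mid x_0,x_4]\big\|_2\le e^{-c_0\lambda_0/\kappa}\|F\|_2 .$$
\end{lemma}

\begin{proof}
Under $\mathrm{Ric}\ge-\kappa$, local hypercontractivity \cite[Theorem 3.1]{BBG} gives, for $g\ge0$,
$$\big(\mathsf H_{3\tau}(\mathsf H_\tau g)^{\rho}\big)^{1/\rho}\le\big(\mathsf H_{4\tau}g^2\big)^{1/2},\qquad\text{where }\ \rho=1+\frac{1-e^{-8}}{1-e^{-6}}>2 .$$
Let $\rho'<2$ be the conjugate exponent, and put $a=2/\rho'\in(1,2)$. Fix $x_0$. By the Markov property at $x_3$ and duality,
$$\EE_{x_0}\big|\EE[F\mid x_0,x_4]\big|^2\le\big(\EE_{x_0}|F|^{\rho'}\big)^{a}=(\mathsf H_\tau\varphi)(x_0)^a,$$
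where $\varphi(x_1)=\EE[\,|F|^{\rho'}\mid x_1]$. Jensen's inequality gives $\|\varphi\|_a^a\le\|F\|_2^2$. By interpolation between $L^1$ and $L^2$, the norm of $\mathsf H_\tau$ on $L^a$ is at most $e^{-2\lambda_0\tau(1-1/a)}$. Integrating over $x_0$ proves the lemma with $c_0=a-1$.
\end{proof}

\subsection{Discretization}
We use the Gaussian bounds of Li and Yau \cite{LY}. For fixed $t$ and $\delta>0$, and with a constant depending on $M$, $t$ and $\delta$,
$$C^{-1}e^{-(1+\delta)d(x,y)^2/4t}\le h_t(x,y)\le Ce^{-(1-\delta)d(x,y)^2/4t}.$$
Let $T$ be large, and suppose that $d(x_0,x_4)=\ell\le2T+O(1)$. If one of the four steps is longer than $T$, the sum of their squares is at least
$$T^2+(\ell-T)_+^2/3\ge(\ell^2+T^2)/4 .$$
Take $\delta=1/20$, and use a further factor $e^{-\delta d^2/4\tau}$ in each step to integrate over $x_1,x_2,x_3$. Conditionally on $x_0$ and $x_4$, the probability of a step longer than $T$ is then at most
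\begin{equation}\label{tail}
C\exp\Big(\frac{3\delta\ell^2-(1-2\delta)T^2}{16\tau}\Big),
\end{equation}
which tends to $0$ uniformly as $T\to\infty$.

Fix a small $\eta>0$. Choose $T_0$ so that a step is longer than $T_0$ with probability less than $\eta$, and then choose $T\gg T_0$. Let $V$ be a $\pi_1(M)$-invariant partition of $\tilde M$ into Borel cells of positive volume and very small diameter, with finitely many orbits. For cells $U,U'$ at distance at most $T$, let $\omega(U,U')$ be a rational number within a factor $1\pm\eta$ of $\int_U\int_{U'}h_\tau$, chosen symmetrically and invariantly. Put $\omega=0$ otherwise.

This is a network. Indeed, its edges can be subdivided across triangles into edges between touching cells, and loops of such edges can be filled using a finely triangulated null-homotopy in $\tilde M$. We postpone the scaling of $\pi$, which does not affect forgetfulness.

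If $\eta$ and the cells are small enough, the stationary measure of each admissible sequence of at most five cells is within a factor $2$ of its Brownian measure. Let $F\ge0$ be a function of the three middle cells. Write $F=F_1+F_2$, where $F_2$ is the part on which one of the two outer steps joins cells at distance more than $T_0$. Then $\|F_2\|_2\le3\sqrt\eta\,\|F\|_2$.

On the support of $F_1$, the first and last cells are at distance at most $2T+O(1)$. By \eqref{tail}, the stationary measure of such a pair of cells is at least a quarter of its Brownian measure. Hence, by the Cauchy--Schwarz inequality and Lemma \ref{brownian},
$$\big\|\EE[F_1\mid U_0,U_4]\big\|_2^2\le32\,e^{-2c_0\lambda_0/\kappa}\|F\|_2^2 .$$
It suffices to test forgetfulness on nonnegative functions, so the network is $(6e^{-c_0\lambda_0/\kappa}+3\sqrt\eta)$-forgetful. This proves Theorem \ref{ricci}. \qed

\subsection{Proof of Corollaries \ref{closed} and \ref{bounding}}
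The manifold $M$ is aspherical, and $\pi_1(M)$ is torsion-free and hyperbolic. We may take $\kappa=(n-1)b^2$, and McKean's inequality \cite{McK} gives $\lambda_0\ge(n-1)^2/4$. So Theorem \ref{ricci} applies when $n\ge(4C_0+1)b^2$. Corollary \ref{closed} is Theorem \ref{main}(1). For Corollary \ref{bounding}, apply Theorem \ref{main}(2) to a rational class whose boundary is the fundamental class of the loops. \qed

\section{Conclusions}\label{Sec-conclusions}

The only geometric input to our construction is the inequality of Definition \ref{forgetful}, together with the local-to-global principle. Its cost is that the surfaces are not nearly geodesic and the constant $C$ is very large. The questions of Thurston and Calegari in small dimension with variable curvature are not answered here, nor is Gromov's question whether every one-ended hyperbolic group has a surface subgroup. We close with three narrower questions.

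\begin{question}
Does the fundamental group of every closed negatively curved manifold of sufficiently large dimension have a $10^{-54}$-forgetful network, whatever its pinching?
\end{question}

\begin{question}
Does the conclusion of Theorem \ref{main} hold for a closed manifold with torsion-free hyperbolic fundamental group as soon as $\mathrm{Ric}\ge-\kappa$ and $\lambda_0>\kappa$?
\end{question}

This is the inequality under which Bochner's formula excludes nonzero $L^2$ harmonic $1$-forms on the universal cover.

\begin{question}
In Corollary \ref{bounding}, does an integrally null-homologous multicurve bound without passing to a cover?
\end{question}

Our boundary curves are long powers because each of them fills an entire face of a piece.

\begin{thebibliography}{99}

\bibitem{BBG} D.~Bakry, F.~Bolley and I.~Gentil, \emph{Dimension dependent hypercontractivity for Gaussian kernels}, Probab. Theory Related Fields \textbf{154} (2012).

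\bibitem{Bow} L.~Bowen, \emph{Free groups in lattices}, Geom. Topol. \textbf{13} (2009).

\bibitem{Ca-homology} D.~Calegari, \emph{Surface subgroups from homology}, Geom. Topol. \textbf{12} (2008).

\bibitem{Ca-faces} D.~Calegari, \emph{Faces of the scl norm ball}, Geom. Topol. \textbf{13} (2009).

\bibitem{Ca-free} D.~Calegari, \emph{Stable commutator length is rational in free groups}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{CW} D.~Calegari and A.~Walker, \emph{Random groups contain surface subgroups}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{GT} M.~Gromov and W.~Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987).

\bibitem{Ham} U.~Hamenst\"adt, \emph{Incompressible surfaces in rank one locally symmetric spaces}, Geom. Funct. Anal. \textbf{25} (2015).

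\bibitem{KLM} J.~Kahn, F.~Labourie and S.~Mozes, \emph{Surface groups in uniform lattices of some semi-simple groups}, Acta Math. \textbf{232} (2024).

\bibitem{KM1} J.~Kahn and V.~Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012).

\bibitem{KM2} J.~Kahn and V.~Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem{KR} J.~Kahn and Z.~Rao, \emph{Surface subgroups for cocompact lattices of isometries of $\mathbb H^{2n}$}, preprint.

\bibitem{KW} J.~Kahn and A.~Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. \textbf{170} (2021).

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem{LM} Y.~Liu and V.~Markovic, \emph{Homology of curves and surfaces in closed hyperbolic $3$-manifolds}, Duke Math. J. \textbf{164} (2015).

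\bibitem{LS} L.~Lu and L.~Sz\'ekely, \emph{Using Lov\'asz Local Lemma in the space of random injections}, Electron. J. Combin. \textbf{14} (2007), R63.

\bibitem{McK} H.~P.~McKean, \emph{An upper bound to the spectrum of $\Delta$ on a manifold of negative curvature}, J. Differential Geom. \textbf{4} (1970).

\end{thebibliography}

\end{document}
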